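\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\KK{{\mathbb K}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\O{{\mathcal O}}
\def\oo{{\mathfrak o}}
\def\pp{{\mathfrak p}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\Ga}{{{\mathbb G}_a}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cN}{{\mathcal N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[$\Ga$-invariants in dimension four]{Hilbert's fourteenth problem for group actions on affine four-space in positive characteristic}
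\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Zariski, an action of the additive group on an affine space of dimension at most three has finitely generated invariants. We prove the same in dimension four, over every field of characteristic $p\geq 7$ and with no restriction on the action. The result extends to all affine algebraic groups acting on four-space, and to unipotent groups acting on any affine space with invariants of transcendence degree three. In characteristics $2$, $3$ and $5$, we obtain finite generation when the ring of invariants itself carries a non-trivial additive group action.
\end{abstract}

\maketitle

\section{Introduction}

When an algebraic group acts on a polynomial ring $B=\kk[x_1,\dots,x_n]$, Hilbert's Fourteenth Problem asks whether finitely many invariants generate all the others. For reductive groups they do, in any characteristic (cf.~\cite{Nag,Hab}). The difficulty therefore lies with unipotent groups, and it appears already for the additive group $\Ga$. The basic positive result is Zariski's: if $L$ is a subfield of $\Frac B$ of transcendence degree at most two over $\kk$, then $L\cap B$ is finitely generated (cf.~\cite{Zar}). This covers all $\Ga$-actions for $n\leq 3$. Kuroda showed that Zariski's theorem does not extend to arbitrary subfields of transcendence degree three (cf.~\cite{Kuroda}).

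In characteristic zero, Roberts, Freudenburg, and Daigle and Freudenburg found $\Ga$-actions whose invariants are not finitely generated for $n=7$, $6$ and $5$ (cf.~\cite{Rob,Fre,DF99}). For $n=4$, Daigle and Freudenburg proved finite generation for triangular actions (cf.~\cite{DF01}), and Bhatwadekar and Daigle for all actions fixing a variable (cf.~\cite{BD}).

In positive characteristic, the analogs of the three counterexamples have finitely generated invariants. This is due to Kurano for the first one (cf.~\cite{Kur}), and to Dufresne and Maurischat for all three (cf.~\cite{DM}). Recently, Bunnett proved finite generation for every linear action of $\Ga$ (cf.~\cite{Bun}). He also points out that non-linear counterexamples in large dimension follow from work of Doran and Giansiracusa and of Castravet, Laface, Tevelev and Ugaglia. For arbitrary actions, we know of no result in the literature going beyond Zariski's bound $n\leq 3$.

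We settle the case $n=4$ in every characteristic $p\geq 7$: the invariants are always finitely generated. For $p=2,3,5$ our answer is only partial. There we need the ring of invariants to admit a non-trivial $\Ga$-action, as happens when the given action commutes with a second one having different invariants.

The argument of \cite{DM} rests on a single invariant which is monic in one of the variables. In our argument, a similar part is played by a single rational function whose poles at infinity have exactly the right orders. We construct it locally, and prescribe its other zeros and poles using germs of planes in $\AA^n$. The vanishing of the \'etale cohomology of $\AA^n$ guarantees that there are enough such germs. For this to work, the quotient must be fibred by affine lines or by log del Pezzo surfaces, and the minimal model program provides such a fibration.

Several ideas come from earlier work. The logarithmic canonical divisor was used to study $\Ga$-quotients by Miyanishi (cf.~\cite{Miy85}), and the acyclicity of affine space by Bonnet and by Kaliman (cf.~\cite{Bon,Kal}), all for $n=3$ in characteristic zero. Cylinders in Mori fibre spaces were studied by Dubouloz and Kishimoto (cf.~\cite{DK}). Our residue computations follow the pattern of Bloch and Ogus (cf.~\cite{BO}), and the construction of models in Lemma \ref{lem:envelope} is in the spirit of N\'eron's smoothening and Tate's algorithm.

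Section \ref{sec:setup} isolates the two properties of invariant rings that we use, and states the main theorem. In Section \ref{sec:main} we reduce it to two cases. Section \ref{sec:criterion} gives a criterion for finite generation, which we verify for the two cases in Sections \ref{sec:cylinder} and \ref{sec:delpezzo}. Other groups and higher dimensions are treated in Section \ref{sec:general}.

\section{Setup}\label{sec:setup}

Until Section \ref{sec:general}, the field $\kk$ is algebraically closed of characteristic $p>0$. We put $B=\kk[x_1,\dots,x_n]$ and $X=\Spec B$. An action of $\Ga$ on $B$ is the same thing as a locally finite iterative higher derivation (lfihd) $\theta:B\to B[U]$, and its ring of invariants is $B^\theta=\{b\mid \theta(b)=b\}$.

Degrees in $U$ add under multiplication. So $B^\theta$ is \emph{factorially closed}, that is, it contains all factors of its non-zero elements. If $\theta(b)$ has the least possible positive degree, then its leading coefficient $h$ is invariant and $B_h=(B^\theta)_h[b]$ (cf.~\cite{Miy68}). Both facts hold for a lfihd on any domain. We call a subalgebra $A\subseteq B$ \emph{admissible} if
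\begin{enumerate}
\item $A$ is factorially closed and has transcendence degree $3$,
\item $B_h$ is a polynomial ring over $A_h$ for some non-zero $h\in A$.
\end{enumerate}
For $n=4$ and non-trivial $\theta$, the ring $B^\theta$ is admissible.

From now on, $A$ is admissible and $L=\Frac A$. Then $A=L\cap B$ is factorial, and its prime elements remain prime in $B$. The ring $A_h$ is a retract of $B_h$, so it is finitely generated and smooth. For a prime element $q\in A$, let $T_q\subset X$ be its zero set and $v_q$ its valuation on $L$. As $v_q$ is the restriction of the valuation of $T_q$, it is divisorial. The valuation of any other prime divisor of $X$ is trivial on $L$.

We write $H^i$ for \'etale cohomology with coefficients in $\QQ_\ell$, where $\ell\neq p$, and omit Tate twists. Thus $H^i(X)=0$ for $i>0$. The cohomology of a function field means the direct limit over the dense open subsets of a model. It injects into the cohomology of any finitely generated extension field, as one sees by restricting to a multisection and taking the trace.

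If $\kk[f]\subseteq A$ is factorially closed, with $f\notin\kk$, we write $\oo$ for the henselization of $\kk[f]$ at $(f)$, $\KK$ for its field of fractions, and $\KK^s$ for a separable closure. Subscripts such as $A_\oo$ or $X_\KK$ denote base change from $\kk[f]$.

\begin{lem}\label{lem:descent}
Let $A'$ be $A_\KK$, $A_{\KK^s}$, or a localization $A_g$. Let $V\subseteq \Spec A'$ be a dense open subset, smooth of finite type over $\KK$, $\KK^s$, or $\kk$, respectively. Then every class $\alpha\in H^2(\Spec(B\otimes_AA'))$ agrees on a dense open subset with the pull-back of a class in $H^2(V)$.
\end{lem}
\begin{proof}
By (2), the restriction of $\alpha$ over $V_h$ is the pull-back of some $\alpha_0\in H^2(V_h)$. Each prime divisor of $V$ is dominated, with ramification index one, by a prime divisor of $\Spec(B\otimes_AA')$. The residue of $\alpha_0$ along the former pulls back to the residue of $\alpha$ along the latter, which is zero. Hence all residues of $\alpha_0$ on $V$ vanish, and $\alpha_0$ extends to $V$ by purity.
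\end{proof}

\begin{lem}\label{lem:local}
Let $R$ be an excellent domain, and $A'\supseteq R$ a normal domain such that $A'_g$ is finitely generated over $R$ for some non-zero $g\in A'$. Suppose that $A'$ becomes finitely generated over the henselization of $R$ at each closed point. Then $A'$ is finitely generated over $R$.
\end{lem}
\begin{proof}
Fix a closed point $s$. By faithful flatness, there is a finitely generated normal subalgebra $A''\ni g$ with $A''_g=A'_g$ and $A''_s=A'_s$. It is cut out in $A'_g$ by the valuations of the finitely many components of $\{g=0\}$ in $\Spec A''$. The components which survive in $A''_s$ have valuations non-negative on $A'$. The others disappear over some neighbourhood of $s$, and over this neighbourhood $A''=A'$. Finitely many such neighbourhoods cover $\Spec R$.
\end{proof}

Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $\theta$ be a lfihd on $B=\kk[x_1,x_2,x_3,x_4]$.
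\begin{enumerate}
\item If $p\geq 7$, then $B^\theta$ is finitely generated.
\item For every $p$, if $B^\theta$ admits a non-trivial lfihd, then $B^\theta$ is finitely generated.
\end{enumerate}
\end{thm}

\section{Main Results}\label{sec:main}

Here we deduce Theorem \ref{thm:main} from Theorems \ref{thm:cylinder} and \ref{thm:delpezzo}, which treat cases (ii) and (iii) of the next proposition. We use resolution of singularities for threefolds (cf.~\cite{CP}) and two theorems of Birkar and Waldron, valid for $p\geq 7$ (cf.~\cite[Theorems 1.7 and 1.2]{BW}).

The first concerns a $\QQ$-factorial projective dlt threefold pair $(W,D)$ with a projective contraction $W\to Z$. If $K_W+D$ is not pseudo-effective over $Z$, then some $(K_W+D)$-minimal model program over $Z$ ends with a Mori fibre space. The second is the base point free theorem. It implies that a divisor which is numerically trivial on the fibres of such a Mori fibre space is $\QQ$-linearly trivial on its generic fibre.

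\begin{prop}\label{prop:cases}
Let $p\geq 7$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $A$ is finitely generated.
\item[(ii)] There are a factorially closed subalgebra $R\subset A$ of transcendence degree $2$ and an element $u\in A$ such that $A\otimes_R\Frac R=(\Frac R)[u]$.
\item[(iii)] There are a factorially closed subalgebra $\kk[f]\subset A$, a normal projective surface $G$ over $F=\kk(f)$, and a prime divisor $D\subset G$, such that $G\setminus D=\Spec A_F$, the pair $(G,D)$ is plt, and both $D$ and $-(K_G+D)$ are ample.
\end{enumerate}
\end{prop}
\begin{proof}
For a normal model $G$ of $L$ over a subfield, let $D_G$ be the sum of the finitely many prime divisors whose valuation is none of the $v_q$. A \emph{log model} is a smooth projective model $W$ of $L$ over $\kk$ on which every $v_q$ is a divisor and $D_W$ has simple normal crossings. Every projective model over $\kk$ is dominated by a log model.

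Let $F\supseteq \kk$ be a proper subfield of $L$ which is algebraically closed in $L$. Call $F$ \emph{negative} if some log model $W$ maps to a normal projective model $Z$ of $F$, with $K_W+D_W$ not pseudo-effective over $Z$. Since pseudo-effectivity is preserved by birational push-forward, we have:
\begin{itemize}
\item[$(*)$] If $L$ has a normal projective model $G$ over $F$ with a divisor $D\geq D_G$ such that $-(K_G+D)$ is ample, then $F$ is negative.
\end{itemize}

\emph{Step 1: $\kk$ is negative.} Let $W$ be a log model. The map $X\dashrightarrow W\setminus D_W$ is generically smooth, and it is defined outside a subset of codimension two. Its restriction to a general affine subspace $\AA^3\subseteq X$ is therefore generically \'etale and defined in codimension one. Extend it to $\varphi:\PP^3\dashrightarrow W$, and let $H$ be the plane at infinity. Logarithmic $3$-forms on $(W,D_W)$ pull back to logarithmic $3$-forms on $(\PP^3,H)$. So a general line $l$ satisfies
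\[(K_W+D_W)\cdot\varphi_*l\leq (K_{\PP^3}+H)\cdot l=-3.\]
These curves sweep out a dense subset of $W$, so $K_W+D_W$ is not pseudo-effective.

\emph{Step 2: a Mori fibre space.} Choose a negative $F$ of maximal transcendence degree, with $W\to Z$ as above. The minimal model program yields a Mori fibre space $W'\to Q$ over $Z$, with $(W',D_{W'})$ dlt and $\QQ$-factorial. By $(*)$ the field $\kk(Q)$ is negative, so it equals $F$.

Let $G$ be the generic fibre of $W'\to Q$, and $D=D_G$. Then $-(K_G+D)$ is ample, and so is every non-zero effective divisor on $G$. Elements of $A$ have poles only along $D$, so $D\neq 0$ and $G\setminus D$ is affine. Its coordinate ring is obtained from $A$ by inverting those primes $q$ for which $v_q$ is not a divisor on $G$.

\emph{Step 3: every unit on $G\setminus D$ lies in $F$.} Suppose that $e\notin F$ is a unit. Then $D$ has at least two components. If $G$ is a curve, this contradicts $\deg(K_G+D)<0$.

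Otherwise, let $G^\sharp$ be the normalization of the graph of $e$ in $G\times\PP^1$. The map $G^\sharp\to G$ has fibres of dimension at most one. Its exceptional divisors therefore lie over points of codimension two where a zero and a pole of $e$ meet. At such points the dlt pair $(G,D)$ has simple normal crossings and $e$ is a unit times a monomial, so the modification is toroidal. Hence $K_{G^\sharp}+D^\sharp$ is the pull-back of $K_G+D$, where $D^\sharp$ is the reduced preimage of $D$. It follows that $-(K_{G^\sharp}+D^\sharp)$ is ample on the generic fibre of $G^\sharp\to\PP^1$. By $(*)$, the algebraic closure of $F(e)$ in $L$ is negative, contrary to the choice of $F$.

\emph{Step 4: conclusion.} By Step 3, the primes inverted in Step 2 lie in $F$. They include every $q$ such that $v_q$ is non-trivial on $F$. Thus $R=A\cap F$ is factorially closed, $\Frac R=F$, and $G\setminus D=\Spec(A\otimes_RF)$.

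If $\dim G=3$, this gives (i). If $\dim G=1$, then $\deg(K_G+D)<0$ forces $G=\PP^1_F$ and $\deg D=1$, which gives (ii). Let $\dim G=2$. By Zariski's theorem, $\Spec R$ is an affine curve. It is factorial and has only constant units, so $R=\kk[f]$. If $D$ had two components, a non-trivial combination of them would be numerically trivial, hence $\QQ$-linearly trivial, contradicting Step 3. So $D$ is prime, the pair is plt, and (iii) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\theta$ is non-trivial, so that $A=B^\theta$ is admissible. If $p\geq 7$, we apply Proposition \ref{prop:cases}, followed by Theorem \ref{thm:cylinder} in case (ii) and Theorem \ref{thm:delpezzo} in case (iii). If $A$ has a non-trivial lfihd, its ring of invariants $R$ satisfies (ii), and Theorem \ref{thm:cylinder} holds for every $p$.
\end{proof}

\section{A Criterion for Finite Generation}\label{sec:criterion}

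We treat two situations together. In each there are a ring $A'$, a normal affine scheme $Y$ with $\O(Y)\subseteq A'$, an element $g\in\O(Y)$, and a model $V\to Y$ of $\Frac A'$ with a prime divisor $S$. We write $\pi$ for the morphism $\Spec(B\otimes_AA')\to Y$.
\begin{enumerate}
\item[(I)] $A'=A$ and $Y=\Spec R$, where $R\subset A$ is factorially closed of transcendence degree $2$, and $A_g=R_g[u]$ with $u\in A$. Here $V=\PP^1_Y$, with coordinate $u$, and $S$ is the section $u=\infty$. Note that $R$ is finitely generated by Zariski's theorem.
\item[(II)] $A'=A_\oo$ and $g=f$, where $\kk[f]\subset A$ is factorially closed. The scheme $Y$ is of finite type over $\oo$, with $\O(Y)_f=A_\KK$. Here $V=Y$, and $S$ is the reduced special fibre. We assume that $S$ is irreducible, that the closure of $\pi(T_f)$ is a curve, and that $S$ is geometrically unibranch at all points of this curve.
\end{enumerate}
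Let $q$ run over the prime factors of $g$, and put $T=\bigcup T_q$. In both situations the closure $C_q$ of $\pi(T_q)$ is a curve, and $A'$ is cut out in $A'_g$ by the conditions $v_q\geq 0$.

Let $\tilde C_q$ be the normalization of $C_q$ in the algebraic closure of $\kk(C_q)$ in the residue field of $v_q$, and let $\tilde C=\bigsqcup\tilde C_q$. The normalization of $T_q$ maps to $\tilde C_q$. Pulling back a closed point $c\in \tilde C$ and pushing forward to $X$, we get a cycle $[T_c]$ of codimension two. As $\tilde C$ is affine, every divisor $\nu=\sum\nu_c\,c$ on it, with rational coefficients, is the residue of some class $\eta_\nu\in H^1(\tilde C\setminus\operatorname{Supp}\nu)$.

\begin{lem}\label{lem:residue}
The class of $[T_c]$ in $H^4_T(X)$ is zero. If $\sum\nu_c[T_c]=0$ as a cycle, then at the generic points of $T$ the pull-back of $\eta_\nu$ is the residue of a class in $H^2(X\setminus T)$.
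\end{lem}
\begin{proof}
For a sufficiently large closed subset $\Xi\subset T$ of codimension two in $X$, purity gives an exact sequence
\[0\to H^3_T(X)\to H^1(T\setminus\Xi)\to\bigoplus_\xi\QQ_\ell\cdot\xi\to H^4_T(X),\]
where $\xi$ runs over the components of $\Xi$ of codimension two. The pull-back of $\eta_\nu$ maps to $\sum\nu_c[T_c]$. Both claims follow, since $H^3(X)=0$ makes $H^2(X\setminus T)\to H^3_T(X)$ surjective.
\end{proof}

We now describe the poles of the function we want to construct. Let $\O_{Y,C_q}$ be the local ring at the generic point of $C_q$. The scheme $V\otimes\O_{Y,C_q}$ has dimension two. Choose a resolution $V^q$ of it on which $v_q$ is a component $Z_q$ of the closed fibre. The other components of this fibre have a negative definite intersection matrix. So there is a unique $\QQ$-divisor $P^q$ which is the strict transform of $S$ plus a combination of these other components, and which has degree zero on each of them.

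Consider the union of the strict transform of $S$ with these other components. By negative definiteness, $P^q$ is effective, and its support is the connected component of this union which contains $S$. For the same reason, a function whose poles lie in the union has no poles on its remaining connected components. Therefore
\begin{equation}\label{eq:sections}
A'\otimes\O_{Y,C_q}=\Gamma(V^q\setminus P^q,\O_{V^q}).
\end{equation}

Fix a closed point $s\in\bigcup C_q$, and let $\O_s$ be the henselization of $Y$ at $s$. A branch of $C_q$ at $s$ is a prime $\pp\subset\O_s$. We write $V^\pp$ and $P^\pp$ for the base change of $V^q$ and $P^q$ to $(\O_s)_\pp$. The curve $Z_q$ splits into components $Z_c$, one for each point $c\in\tilde C_q$ over the branch $\pp$. Let $e_c$ be the local degree of $\tilde C_q$ at $c$ over the normalization of this branch. Intersection numbers on $V^\pp$ are degrees over the residue field of $\pp$.

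Let $\xi_1,\dots,\xi_r$ be the components of $\pi^{-1}(s)$, where a priori $r$ may be zero. They have codimension two in $X$, and for $c$ over $s$ we write
\[[T_c]=\sum_j m_{cj}\,\xi_j.\]
Take a general plane in $X$ through a general point of $\xi_j$, and henselize it at this point. The resulting regular germ is quasi-finite, hence finite, over $\O_s$. It maps to $V\otimes \O_s$, and we let $\Sigma_j$ be its push-forward, which is a divisor. In situation (I), $\Sigma_j$ is the divisor of zeros of the characteristic polynomial of $u$ on the germ.

The punctured germ avoids any subset of codimension two in $X$ given in advance. So the strict transform $\tilde\Sigma_j\subset V^\pp$ avoids $P^\pp$, as well as all components of the closed fibre other than the $Z_c$. Where it meets $Z_c$, this curve has the equation $q=0$. The projection formula now gives
\begin{equation}\label{eq:degree}
\tilde\Sigma_j\cdot Z_c=e_c\,m_{cj}.
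\end{equation}
For $a\in\QQ^r$, put $\Sigma_a=\sum a_j\Sigma_j$. We call $a$ \emph{balanced} if
\[e_c\sum_j m_{cj}a_j=P^\pp\cdot Z_c\qquad\text{for all branches $\pp$ at $s$ and all $c$ over $\pp$.}\]
The $a_j$ are allowed to be negative. This is what reduces the problem to linear algebra.

\begin{prop}\label{prop:criterion}
Suppose that at every closed point $s\in\bigcup C_q$ there is a balanced vector $a$. In situation (II), suppose also that the class of $\Sigma_a$ in $\Cl(\O_s)_\QQ$ is zero. Then $A'$ is finitely generated over $\O(Y)$.
\end{prop}
\begin{proof}
Away from $\bigcup C_q$ we have $A'=A'_g$. By Lemma \ref{lem:local}, it suffices to show that $\cA=A'\otimes\O_s$ is finitely generated over $\O_s$ for $s\in\bigcup C_q$.

We let $\pp$ run over all primes with $\dim\O_s/\pp=1$. If $\pp$ is not a branch of any $C_q$, put $V^\pp=V\otimes(\O_s)_\pp$, and let $P^\pp$ be the possibly empty divisor induced by $S$. By \eqref{eq:sections}, $\cA_\pp$ is the ring of functions on $V^\pp\setminus P^\pp$ for all $\pp$. Moreover, $\tilde\Sigma_j$ avoids $P^\pp$, and $P^\pp$ is connected because $S\otimes\O_s$ is irreducible. If $y\in\O(Y)$ vanishes at $s$ but on no $C_q$, then $y$ is a non-zero-divisor on $A'/gA'$, and hence on $\cA/g\cA$. So $\cA=\cA_g\cap\cA_y=\bigcap_\pp\cA_\pp$.

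\emph{Step 1: there are $N>0$ and a rational function $\Psi$ with}
\begin{equation}\label{eq:psi}
\dv\Psi=N(\tilde\Sigma_a-P^\pp)\quad\text{on every }V^\pp.
\end{equation}
By \eqref{eq:degree}, when $\pp$ is a branch, the right-hand side has degree zero on every component of the closed fibre.

In situation (II), the divisor $S\otimes\O_s$ is irreducible, so it is a rational multiple of $\dv f$. Hence there is $\Psi$ with divisor $N(\Sigma_a-S)$ on $\Spec\O_s$. The two sides of \eqref{eq:psi} then differ by a numerically trivial exceptional divisor, which must be zero.

In situation (I), intersecting with a whole closed fibre shows that $\Sigma_a$ has degree one over $\O_s$. So a product of powers of characteristic polynomials has divisor $N(\Sigma_a-S)$ on $\PP^1_{\O_s}$. For this function, the two sides of \eqref{eq:psi} differ by a multiple $\lambda_\pp$ of the closed fibre, where $\lambda_\pp=0$ unless $\pp$ is a branch. As $r\geq 1$, the ring $\O_s$ has a finite extension which is a regular local ring. Taking norms, we see that $\Cl(\O_s)$ is torsion. After passing to a power, we may thus divide by an element of $\Frac\O_s$ with divisor $\sum\lambda_\pp\pp$.

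\emph{Step 2: separating the poles.} Let $W$ be the normalization, in $\Frac\cA$, of the closure of the image of $\Psi$ in $\PP^1_{\O_s}$. It is normal, it is finite over $\PP^1_{\O_s}$, and it has dimension three at each closed point. The Cartier divisor $W_\infty=\{\Psi=\infty\}$ is finite over $\O_s$. Let $P$ be its component corresponding to $S$. We claim that $P$ meets no other component of $W_\infty$.

The normalized graph of $\Psi$ over $V^\pp$ is isomorphic to $V^\pp$ near $P^\pp$, and $P^\pp$ is open and closed in its polar locus. This graph maps to $W\otimes(\O_s)_\pp$ properly and birationally, hence with connected fibres. So $P^\pp$ is the full preimage of an open and closed subset of $W_\infty\otimes(\O_s)_\pp$. This subset is $P\otimes(\O_s)_\pp$, since $P^\pp$ is connected and its components other than $S$ are contracted.

Thus $P$ can meet the other components only at the finitely many closed points of $W_\infty$. But by Grothendieck's connectedness theorem, a hypersurface in an excellent normal local scheme of dimension three stays connected when the closed point is removed (apply \cite[XIII, 2.1]{SGA2} to the completion). This proves the claim.

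We have also seen that the ring of functions on $W\setminus P$ has localization $\cA_\pp$ at each $\pp$. The closed fibre of $W$ has codimension at least two, so this ring is $\cA$.

\emph{Step 3: finite generation.} We conclude with an argument of Zariski and Fujita (cf.~\cite{Fuj}). With the scheme structure induced by $W_\infty$, the divisor $P$ is Cartier and affine. So the maps $H^1(W,\O_W(iP))\to H^1(W,\O_W((i+1)P))$ of coherent cohomology are surjective. These are Noetherian modules, so the maps are bijective for large $i$. Then all sections of $\O_W(iP)|_P$ lift to $W$, and $\O_W(iP)$ is globally generated. Hence $W\setminus P$ is the preimage of an affine chart under a proper morphism to a projective space over $\O_s$, and its ring of functions is finitely generated.
\end{proof}

\section{The Cylinder Case}\label{sec:cylinder}

\begin{thm}\label{thm:cylinder}
Let $p$ be arbitrary. If $A$ satisfies (ii) of Proposition \ref{prop:cases}, then $A$ is finitely generated.
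\end{thm}
\begin{proof}
Let $Y=\Spec R$. The dominant morphism $X\to\Spec R[u]$ contracts only finitely many divisors. So there is a non-zero $g\in R$ such that $A_g=R_g[u]$ and $Y_g$ is smooth, and we are in situation (I).

Fix $s$. By linear duality, a balanced vector exists if every relation $\sum\nu_c[T_c]=0$ among the points $c$ over $s$ satisfies
\begin{equation}\label{eq:dual}
\sum_c\frac{\nu_c}{e_c}\,P^\pp\cdot Z_c=0,
\end{equation}
where $\pp$ is the branch below $c$.

Given such a relation, Lemma \ref{lem:residue} provides $\alpha\in H^2(X_g)$ whose residue is the pull-back of $\eta_\nu$. By Lemma \ref{lem:descent}, it agrees generically with the pull-back of some $\alpha_0\in H^2(Y_g\times\AA^1)=H^2(Y_g)$. So on $\tilde C_q$, the class $\eta_\nu$ is generically the pull-back of the residue $\eta_q\in H^1(\kk(C_q))$ of $\alpha_0$. If $\nu_\pp$ denotes the residue of $\eta_q$ at the branch $\pp$, we get $\nu_c=e_c\nu_\pp$.

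The sum $\sum_\pp\nu_\pp$ is the image of $\alpha_0$ under two consecutive boundary maps in the Borel--Moore homology of $Y$, so it is zero (cf.~\cite{BO}). On the other hand, for fixed $\pp$, the sum $\sum_cP^\pp\cdot Z_c$ is the degree of $P^\pp$ on the whole closed fibre, which is $1$. This proves \eqref{eq:dual}, and Proposition \ref{prop:criterion} applies.
\end{proof}

\section{The del Pezzo Case}\label{sec:delpezzo}

In this section $p\geq 7$, and $f$, $F$, $G$, $D$ are as in (iii) of Proposition \ref{prop:cases}. We first determine the generic fibre. We then construct a scheme $Y$ as in situation (II) whose local class groups we can control. Rational double points are abbreviated to RDPs.

\begin{lem}\label{lem:generic}
Either $A_F$ is a polynomial ring in two variables, or $A_F=F[x,y,z]/(\Phi_0+\Phi_1)$, where $\Phi_0$ is homogeneous for some positive weights and defines an RDP over $\bar F$, and $\Phi_1$ has smaller weight.

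The surface $\Spec A_{\bar F}$ has at worst RDPs. If $V$ is its smooth locus or its minimal resolution, then $H^1(V)=0$, the group $\Pic V$ is finitely generated, and $H^2(V)$ is spanned by divisor classes.
\end{lem}
\begin{proof}
As $A_F$ is factorial, $\Cl(G)=\ZZ\cdot D$. So $K_G+D\sim-bD$ with $b\geq 1$, and the ring $\cR=\bigoplus_{i\geq0}H^0(G,\O_G(iD))$ is factorial, with $\omega_\cR\cong\cR(-b-1)$. Let $t\in\cR_1$ be the equation of $D$. Then $\cR/(t-1)=A_F$, and the domain $\bar\cR=\cR/(t)$ is its associated graded ring. Let $\cN$ be the normalization of $\bar\cR$. We will show that $\bar\cR=\cN$.

Since $(G,D)$ is plt, the curve $D$ is regular and its different $\Delta$ has coefficients less than $1$ (cf.~\cite[3.35--3.36]{Kol}). By Demazure's construction, $\cN=\bigoplus H^0(D,\lfloor iE\rfloor)$ for a $\QQ$-divisor $E$ representing $D|_D$. Let $d_w$ be the denominator of $E$ at a point $w\in D$. The graded pieces of $\omega_\cN$ are the spaces $H^0(D,\lfloor K_D+\sum(1-1/d_w)w+iE\rfloor)$ (cf.~\cite{Wat}).

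The residue along $t=0$ of a generator of $\omega_\cR$ is a rational section of $\omega_\cN$ of degree $b$, whose divisor is minus the conductor. Regard this section as a form on $D$, and use it to compute $K_D+\Delta=-bE$. This gives
\[\Delta=\sum_w\Bigl(1-\frac1{d_w}+\frac{\gamma_w}{d_w}\Bigr)w,\]
where $\gamma_w\geq 0$ is the multiplicity of the conductor over $w$. So all $\gamma_w$ vanish. Hence $\bar\cR$ is regular away from the vertex, it agrees with $\cN$ in large degrees, and $\omega_\cN\cong\cN(-b)$.

As $\deg(K_D+\Delta)<0$, the curve $D$ is a regular conic over the field $\cN_0$, and it is smooth because $p\neq2$. The points with $d_w>1$ have degree at most $3$, so they are separable. Thus, over an algebraic closure of $\cN_0$, the ring $\cN$ remains normal. It is Gorenstein with negative $a$-invariant, so it becomes regular or an RDP. For $p\geq 7$ such rings are Frobenius split (cf.~\cite{Hara}), and this property descends to $\cN$.

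We now use Frobenius adjunction, as in \cite{Das}. Let $\varphi$ be a homogeneous generator of the $p^{-1}$-linear endomorphisms of $\cR$. The map $\varphi(t^{p-1}\,\cdot\,)$ induces an endomorphism $\bar\varphi$ of $\bar\cR$, which is a generator on the regular locus. It therefore extends to a generator for $\cN$, that is, to the Frobenius trace of $\omega_\cN\cong\cN(-b)$. As $\cN$ is Frobenius split, $\bar\varphi$ maps $\cN_{pj-b}$ onto $\cN_{j-b}$. So for $i\geq 0$ and large $e$,
\[\cN_i=\bar\varphi^{\,e}(\cN_{p^e(i+b)-b})\subseteq\bar\varphi^{\,e}(\bar\cR)\subseteq\bar\cR.\]
Hence $\bar\cR=\cN$ and $\cN_0=F$. This ring is a polynomial ring or a hypersurface, and lifting its generators gives the first claim.

The singularities of $\Spec A_{\bar F}$ are deformations of the vertex, so they are RDPs. Near $D_{\bar F}\cong\PP^1$, the pair $(G_{\bar F},D_{\bar F})$ is locally the quotient of a smooth pair by a group scheme $\mu_d$, so it is toric. The ring $\cR$ is Cohen--Macaulay, so $H^1(G,\O_G)=0$. As the singularities are rational and $-K_G$ is ample, $G_{\bar F}$ is a rational surface by Castelnuovo's criterion. Thus $V$ is obtained from a smooth projective rational surface by removing trees of smooth rational curves whose classes are independent. The remaining claims follow from the Gysin sequence.
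\end{proof}

Put $T=T_f$ and $v=v_f$. For a Weil divisor $\Gamma$ on $\Spec A_\KK$, let $\Gamma_X$ be the closure in $X_\oo$ of its pull-back to $X_\KK$.

\begin{lem}\label{lem:cohomology}~
\begin{enumerate}
\item Every class in $H^2(X\setminus T)$ has residue zero along $T$.
\item If the cycle $\Gamma_X\cdot T$ has class zero in $H^4_T(X)$, then $\Gamma$ is torsion in $\Cl(A_\KK)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $V$ be the smooth locus of $\Spec A_\KK$, and $I$ the Galois group of $\KK^s/\KK$. By Lemma \ref{lem:generic}, $H^2(V)$ injects into $H^2(V_{\KK^s})^I$, and both $H^2(V)$ and $H^2(V_{\KK^s})$ are spanned by divisor classes. By Lemma \ref{lem:descent}, every class in $H^2(X_\KK)$ or $H^2(X_{\KK^s})$ thus vanishes on a dense open subset. This proves (1). It also shows that $H^2(X_{\KK^s})$ is spanned by divisor classes, so that $I$ acts on it through a finite quotient.

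For (2), we first note that $H^3(X_\oo)\to H^3(X_{\KK^s})$ is injective. Indeed, an element of its kernel is a section of $R^3f_*\QQ_\ell$ on $\AA^1$ supported at $0$. As $\AA^1$ has cohomological dimension one, every section of this sheaf comes from $H^3(X)=0$.

Let $(f)$ be the Kummer class of $f$, and consider $\beta=c_1(\Gamma_X)\cup(f)\in H^3(X_\KK)$. Its boundary in $H^4_T(X_\oo)=H^4_T(X)$ is, up to sign, the class of $\Gamma_X\cdot T$. So $\beta$ extends to $X_\oo$. It vanishes over $\KK^s$, and therefore $\beta=0$.

The Hochschild--Serre sequence embeds the coinvariants $H^2(X_{\KK^s})_I$ in $H^3(X_\KK)$, and sends the class of $c_1(\Gamma_X)$ to $\pm\beta$. As $I$ acts through a finite quotient, the invariant class $c_1(\Gamma_X)$ is zero in $H^2(X_{\KK^s})$. By admissibility and Lemma \ref{lem:generic}, $\Pic X_{\KK^s}$ is finitely generated modulo $p$-power torsion. So a multiple of $\Gamma_X$ is principal on $X_{\KK^s}$, and on $X_\KK$ by taking norms. Its equation is a unit on the generic fibre of $X_\KK\to\Spec A_\KK$, which is an affine space. Hence the equation lies in $\Frac A_\KK$, and $\Gamma$ is torsion.
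\end{proof}

We construct $Y$ after a ramified base change. Let $\oo_d=\oo[\tau]$ with $\tau^d=f$, and $A^{(d)}=A\otimes_{\kk[f]}\oo_d$. We allow $p$ to divide $d$. The cyclic group $\mu_d(\kk)$, whose order is prime to $p$, acts on $A^{(d)}$. We have $A^{(d)}/(\tau)=A/(f)$, and $v$ extends with $v(\tau)=1/d$.

An \emph{envelope} of level $d$ is a finitely generated $\mu_d(\kk)$-stable $\oo_d$-subalgebra $M\subseteq A^{(d)}$ with $M_\tau=A^{(d)}_\tau$, whose special fibre $\Spec M/(\tau)$ is an integral surface with at worst RDPs. Its \emph{centre} is the closure of the image of $T$ in the special fibre. The group fixes the centre pointwise. The level can be replaced by any multiple without changing the special fibre.

\begin{lem}\label{lem:envelope}
There is an envelope whose centre is not a point.
\end{lem}
\begin{proof}
We use the following equations for RDPs (cf.~\cite{Art77}).
\[\begin{array}{l|l|l}
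\text{type}&\Phi_0&\text{monomials }\sigma_j\\ \hline
\mathsf A_{m-1}&xy+z^m\ \text{ or }\ x^2+y^2+z^m& z^i\ (i<m)\\
\mathsf D_{m+1}&x^2+y^2z+z^m& y,\ z^i\ (i<m)\\
\mathsf D_4,\ \mathsf E_6,\ \mathsf E_8&x^2+y^3+z^m\quad(m=3,4,5)& z^i,\ yz^i\ (i\leq m-2)\\
\mathsf E_7&x^2+y^3+yz^3& y,\ yz,\ z^i\ (i\leq 4)
\end{array}\]
We fix positive rational weights with $\wt\Phi_0=1$. The $\sigma_j$ have weight less than $1$, and they span the quotient by $\Phi_0$ and its partial derivatives.

Since $p\geq 7$, the usual reduction to these forms, by completing squares and cubes, works in the two settings we need. First, over $\KK$ it brings a weighted homogeneous RDP equation to one of these forms up to non-zero coefficients, by a graded change of variables. (For $\mathsf D_4$, note that a binary cubic over $\KK$ has a linear factor or splits over $\KK(f^{1/3})$.) Second, over $\kk$ it can be done with semi-invariant formal coordinates for a cyclic group of order prime to $p$.

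We well-order the types by
\[\text{smooth}<\mathsf A_1<\mathsf A_2<\dots<\mathsf D_4<\mathsf D_5<\dots<\mathsf E_6<\mathsf E_7<\mathsf E_8.\]
Let $s'$ be a point of the surface $\Phi_0+\sum\bar c_j\sigma_j=0$, where $\bar c_j\in\kk$ and $(s',\bar c)\neq(0,0)$. Then:
\begin{itemize}
\item[$(**)$] The type at $s'$ is smaller than that of $\Phi_0$, unless $\Phi_0$ has type $\mathsf A$, $s'=(0,0,z_0)$ with $z_0\neq 0$, and the equation is $\Phi_0(x,y,z-z_0)$.
\end{itemize}
For type $\mathsf A$ this is clear. For type $\mathsf D$, a singular point not of type $\mathsf A$ has vanishing Hessian in $y,z$. It is therefore the origin, and the type drops there unless $\bar c=0$. For type $\mathsf E$, the equation is $x^2+y^3+\alpha(z)y+\beta(z)$. If the type does not drop at a point with $z=z_0$, then one of $\alpha,\beta$ is zero and the other is a power of $z-z_0$, with exponent $3$, $4$ or $5$. The second coefficient of this power is zero, so $z_0=0$ and $(s',\bar c)=(0,0)$.

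\emph{Step 1: a first envelope.} If $A_\KK=\KK[x,y]$, take $\oo[f^ex,f^ey]$ for large $e$. Otherwise, use the presentation of Lemma \ref{lem:generic}, with $\Phi_0$ in the above form up to coefficients in $\KK$. The exponent vectors of $\Phi_0$ are independent. So we can multiply $x,y,z$ by rational powers of $f$ to make these coefficients units. Next, multiply the variables by $f^{e\wt x},f^{e\wt y},f^{e\wt z}$ for large $e$. They now lie in some $A^{(d)}$, and the terms of lower weight become divisible by $\tau$. The algebra they generate is an envelope.

Fix $a\in A$ which is not constant on $T$. For any envelope $M$ there is $e\geq 0$ with $\tau^ea\in M$. If $e=0$, the centre is not a point.

\emph{Step 2: the centre is a smooth point $s$.} Its maximal ideal $\mathfrak m$ lies in $\tau A^{(d)}$. So $M'=M[\mathfrak m/\tau]$ is an envelope, and its special fibre is $\AA^2$. Since $\tau^ea\in\mathfrak m$, we have $\tau^{e-1}a\in M'$. After at most $e$ such steps, the centre is no longer a point.

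\emph{Step 3: the centre is a singular point $s$.} Put the special fibre in normal form at $s$, and then normalize the equation order by order in $\tau$. This can be done equivariantly, since the group is linearly reductive. The completion of $M$ at $s$ becomes
\[\kk[[\tau,x,y,z]]\big/\bigl(\Phi_0+\textstyle\sum c_j\sigma_j\bigr),\qquad c_j\in\tau\kk[[\tau]],\]
with $x,y,z$ semi-invariant. It maps to the $\tau$-adic completion of $A^{(d)}$, so $v$ is defined on it. Put
\[\lambda=\min\Bigl\{\frac{v(x)}{\wt x},\ \frac{v(y)}{\wt y},\ \frac{v(z)}{\wt z},\ \frac{v(c_j)}{1-\wt\sigma_j}\Bigr\}>0.\]
If $v(x),v(y),v(z)$ all exceeded $e/d$, then expanding $\tau^ea$ would show that $a$ is constant on $T$. So $\lambda$ is bounded independently of the coordinates. It lies in a discrete set, and we choose the coordinates to make it maximal.

Raise the level until $f^{\lambda\wt x}$, $f^{\lambda\wt y}$ and $f^{\lambda\wt z}$ are powers of the new uniformizer. Let $M'$ be the affine chart of the weighted blow-up at $s$ with coordinates $x/f^{\lambda\wt x}$, $y/f^{\lambda\wt y}$, $z/f^{\lambda\wt z}$. The ideals defining this blow-up are $\mathfrak m$-primary and stable under the group. So $M'$ is a finitely generated stable $M$-algebra, and it lies in $A^{(d)}$, for the new $d$, by the choice of $\lambda$. Its special fibre is $\Phi_0+\sum\bar c_j\sigma_j=0$, where $\bar c_j$ is the reduction of $c_j/f^{\lambda(1-\wt\sigma_j)}$. Thus $M'$ is an envelope.

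Suppose that its centre is a point $s'$. As the minimum $\lambda$ is attained, $(s',\bar c)\neq(0,0)$. In the exceptional case of $(**)$, we have $v(z)=\lambda\wt z$. At the original level this value is $v(\tau^i)$ for an integer $i$, and $z/\tau^i$ takes the non-zero value $z_0$ on $T$. So $z-z_0\tau^i$ is semi-invariant. Using it in place of $z$ preserves the shape of the equation and increases $\lambda$, a contradiction. Hence the type at $s'$ is smaller than at $s$. After finitely many such steps, either we are done or Step 2 applies.
\end{proof}

\begin{lem}\label{lem:model}
If $A_\oo$ is not finitely generated over $\oo$, then there is a scheme $Y$ as in situation (II) with the following property. For every closed point $s$ of the curve $C=C_f$, the space $\Cl(\O_s)_\QQ$ is finite-dimensional, and each of its elements is the class of a $\QQ$-divisor on $Y$ which does not contain $C$ in its support and is $\QQ$-Cartier at all other points of $C$.
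\end{lem}
\begin{proof}
Take $M$ as in Lemma \ref{lem:envelope}. If its centre were the whole special fibre, then $M/(\tau)$ would inject into $A^{(d)}/(\tau)$. This would give $M=A^{(d)}$, and $A_\oo$ would be finitely generated. So the centre is a curve.

The ring $M$ is normal, because $M_\tau$ is normal and $M/(\tau)$ is reduced. Let $Y=\Spec(M\cap\Frac A_\oo)$. The field extension $\Frac M/\Frac A_\oo$ is normal with automorphism group $\mu_d(\kk)$. So $\Spec M\to Y$ is finite, its fibres are the orbits, and $Y$ is of finite type over $\oo$. As the group acts trivially on the centre, this map is a universal homeomorphism over $C$. The special fibre of $M$ is normal and irreducible, so $S$ is irreducible and geometrically unibranch along $C$.

We now use Artin's theorem on simultaneous resolution of RDPs (cf.~\cite{Art74}). After a finite extension $\oo'$ of $\oo_d$, the scheme $Y'=\Spec(M\otimes\oo')$ admits a proper morphism $\tilde Y\to Y'$ from an algebraic space smooth over $\oo'$, which is the minimal resolution on geometric fibres. By Lemma \ref{lem:generic}, we can enlarge $\oo'$ so that $\Pic\tilde Y$ spans $H^2$ of the geometric generic fibre.

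Let $\mathcal E$ be the set of exceptional curves in the special fibre. We claim that the degree map $(\Pic\tilde Y)_\QQ\to\QQ^{\mathcal E}$ is surjective. Suppose that a combination $\varepsilon$ of these curves is orthogonal to $\Pic\tilde Y$. Its class lies in $H^2_c$ of the special fibre, which is a stalk of the direct image with compact supports. The specialization map of this sheaf carries it to $H^2_c$ of the geometric generic fibre, preserving intersection numbers. There it is orthogonal to all of $H^2$, so it is zero. Hence $\varepsilon^2=0$, and $\varepsilon=0$ by negative definiteness.

Over the henselization $\O'_s$ of $Y'$ at a closed point of the special fibre, a line bundle on $\tilde Y$ of degree zero on all exceptional curves is trivial. This holds because the fibres have dimension at most one and the first direct image of $\O_{\tilde Y}$ vanishes (cf.~\cite[Theorem 12.1]{Lip}). Hence $\Cl(\O'_s)$ is finitely generated. By the claim, any of its elements is, up to torsion, the class of a $\QQ$-divisor on $Y'$ which is $\QQ$-Cartier at all other points of the special fibre. As $Y'$ is regular at the generic point of the centre, we can change this divisor by a principal one so that its support does not contain the centre.

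Finally, $Y'\to Y$ is finite and bijective over $C$. We apply the above to the pull-back of a given element of $\Cl(\O_s)_\QQ$, push forward to $Y$, and divide by the degree.
\end{proof}

\begin{thm}\label{thm:delpezzo}
Let $p\geq 7$. If $A$ satisfies (iii) of Proposition \ref{prop:cases}, then $A$ is finitely generated.
\end{thm}
\begin{proof}
We may replace $f$ by $f-c$ for any $c\in\kk$. So by Lemma \ref{lem:local}, it suffices to show that $A_\oo$ is finitely generated over $\oo$. Suppose that it is not, take $Y$ from Lemma \ref{lem:model}, and fix a closed point $s\in C$. We verify the hypothesis of Proposition \ref{prop:criterion}.

By Lemmas \ref{lem:residue} and \ref{lem:cohomology}(1), a relation $\sum\nu_c[T_c]=0$ forces $\eta_\nu$ to vanish generically, and so $\nu=0$. Thus the rows of the matrix $(m_{cj})$ are independent, and a balanced vector exists. We may change it by any element of the kernel $\Lambda\subseteq\QQ^r$ of this matrix. It remains to prove that
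\[\kappa:\Lambda\to\Cl(\O_s)_\QQ,\qquad a\mapsto[\Sigma_a],\]
is surjective.

For $\delta\in\Cl(\O_s)_\QQ$, choose a divisor $\Gamma^\delta$ as in Lemma \ref{lem:model}, depending linearly on $\delta$. We take the planes defining the $\Sigma_j$ to be general with respect to these divisors and to the singular points of $\Spec A_\KK$. The cycle $\Gamma^\delta_X\cdot T$ lies over finitely many points of $C$. Write $\sum b_j\xi_j$ for its part over $s$, and put
\[\langle\delta,a\rangle=\sum_j a_jb_j\qquad(a\in\Lambda).\]

\emph{Claim 1: if $\langle\delta,\Lambda\rangle=0$, then $\delta=0$.} The assumption means that $\sum b_j\xi_j$ is a combination of the $[T_c]$. Near any other point of $C$, a multiple of $\Gamma^\delta$ has an equation $\psi$ which is a unit at the generic point of $C$. So the part of the cycle over that point is a multiple of $\sum\ord_c(\psi)[T_c]$. By Lemma \ref{lem:residue}, the class of $\Gamma^\delta_X\cdot T$ is zero. By Lemma \ref{lem:cohomology}(2), $\Gamma^\delta$ is $\QQ$-linearly equivalent to a multiple of $S$, and hence to zero.

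\emph{Claim 2: if $\kappa(a)=0$, then $\langle\delta,a\rangle=0$ for all $\delta$.} After scaling $a$, we have $\Sigma_a=\dv\psi$ on $\Spec\O_s$. By \eqref{eq:degree}, the cycle $\Sigma_a\cdot\dv f$ has multiplicity $\sum_ce_c\sum_jm_{cj}a_j=0$ along each branch of $C$. So the divisor of the restriction of $\psi$ to $S\otimes\O_s$ is the zero cycle. Away from $C$ this restriction is a unit, and along $C$ the surface is geometrically unibranch. Hence $\psi$ is a unit on the normalization of $S\otimes\O_s$.

By the projection formula, $b_j$ is the degree over $\KK$ of the zero-cycle $\Gamma^\delta\cdot\Sigma_j$ on $\Spec\O_s[1/f]$. So $\langle\delta,a\rangle$ is the intersection number of $\dv\psi$ and $\dv f$ on the two-dimensional cycle $\Gamma^\delta\otimes\O_s$. Computed in the other order, it is a combination of the orders at $s$ of $\psi$ on curves in $S\otimes\O_s$ which are not branches of $C$. All these orders are zero.

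By the two claims, $\Cl(\O_s)_\QQ$ injects into the dual of its subspace $\kappa(\Lambda)$. As it is finite-dimensional, $\kappa$ is surjective. Proposition \ref{prop:criterion} now shows that $A_\oo$ is finitely generated, contrary to our assumption.
\end{proof}

\section{Generalized Form of the Theorem}\label{sec:general}

So far we have used only that $A$ is admissible. This lets us change both the group and the dimension.

\begin{thm}\label{thm:general}
Let $\kk$ be any field of characteristic $p\geq 7$, and let an affine group scheme $\mathcal G$ of finite type over $\kk$ act on $B=\kk[x_1,\dots,x_n]$. Then $B^{\mathcal G}$ is finitely generated in each of the following cases:
\begin{enumerate}
\item $\mathcal G$ is smooth, connected and unipotent, and $B^{\mathcal G}$ has transcendence degree at most $3$;
\item $n\leq 4$.
\end{enumerate}
\end{thm}
\begin{proof}
Invariants commute with field extensions, and finite generation descends. So we may assume that $\kk$ is algebraically closed.

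(1) By Zariski's theorem, we may assume that the transcendence degree is $3$. The group is generated by copies of $\Ga$, so $A=B^{\mathcal G}$ is factorially closed.

We check the second condition of admissibility, for actions on any finitely generated domain, by induction on $\dim\mathcal G$. Take a central subgroup $\Ga$, with lfihd $\theta$. If $\theta$ is trivial, we pass to the quotient group. If not, the leading coefficients of the $\theta(b)$ of least positive degree form, together with $0$, a non-zero $\mathcal G$-stable vector space. This space contains a non-zero invariant $h$. Then $B_h$ is a polynomial ring over the finitely generated domain $(B^\theta)_h$, to which the induction hypothesis applies.

Thus $A$ is admissible, and we conclude by Proposition \ref{prop:cases} and Theorems \ref{thm:cylinder} and \ref{thm:delpezzo}.

(2) Let $\mathcal U$ be the unipotent radical of $\mathcal G_{\rm red}$. Either $\mathcal U$ acts trivially or (1) applies, so $B^{\mathcal U}$ is finitely generated. The group $\mathcal G_{\rm red}/\mathcal U$ is reductive, so $B^{\mathcal G_{\rm red}}$ is finitely generated (cf.~\cite{Nag,Hab}). For large $e$, the $p^e$-th powers of its elements are $\mathcal G$-invariant. Hence it is finite over $B^{\mathcal G}$, and the Artin--Tate lemma finishes the proof.
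\end{proof}

\begin{rem}~
\begin{enumerate}
\item The hypothesis $p\geq 7$ enters through the minimal model program in Proposition \ref{prop:cases}, and through the analysis of the generic fibre and of rational double points in Lemmas \ref{lem:generic} and \ref{lem:envelope}. For $p=2,3,5$, we do not decide the case of a $\Ga$-action on $\AA^4$ whose ring of invariants has no non-trivial lfihd.
\item The Frobenius map is used for admissible rings only in Lemma \ref{lem:generic}, to prove $\bar\cR=\cN$. In characteristic zero this equality follows from the Kawamata--Viehweg vanishing $H^1(G,\O_G((i-1)D))=0$ for $i\geq 0$, and the rest of the argument applies unchanged.
\end{enumerate}
\end{rem}

\begin{thebibliography}{99}

\bibitem{Art74} M.~Artin, \emph{Algebraic construction of Brieskorn's resolutions}, J. Algebra 29 (1974).

\bibitem{Art77} M.~Artin, \emph{Coverings of the rational double points in characteristic $p$}, in: Complex analysis and algebraic geometry, Iwanami Shoten, 1977.

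\bibitem{BD} S.~M.~Bhatwadekar and D.~Daigle, \emph{On finite generation of kernels of locally nilpotent $R$-derivations of $R[X,Y,Z]$}, J. Algebra 322 (2009).

\bibitem{BW} C.~Birkar and J.~Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. 313 (2017).

\bibitem{BO} S.~Bloch and A.~Ogus, \emph{Gersten's conjecture and the homology of schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974).

\bibitem{Bon} P.~Bonnet, \emph{Surjectivity of quotient maps for algebraic $(\mathbb C,+)$-actions and polynomial maps with contractible fibres}, Transform. Groups 7 (2002).

\bibitem{Bun} D.~Bunnett, \emph{Weitzenb\"ock's theorem in arbitrary characteristic}, arXiv:2611.34749 (2026).

\bibitem{CP} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).

\bibitem{DF99} D.~Daigle and G.~Freudenburg, \emph{A counterexample to Hilbert's fourteenth problem in dimension 5}, J. Algebra 221 (1999).

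\bibitem{DF01} D.~Daigle and G.~Freudenburg, \emph{Triangular derivations of $k[X_1,X_2,X_3,X_4]$}, J. Algebra 241 (2001).

\bibitem{Das} O.~Das, \emph{On strongly $F$-regular inversion of adjunction}, J. Algebra 434 (2015).

\bibitem{DK} A.~Dubouloz and T.~Kishimoto, \emph{Cylinders in del Pezzo fibrations}, Israel J. Math. 225 (2018).

\bibitem{DM} E.~Dufresne and A.~Maurischat, \emph{On the finite generation of additive group invariants in positive characteristic}, J. Algebra 324 (2010); arXiv:1001.3293.

\bibitem{Fre} G.~Freudenburg, \emph{A counterexample to Hilbert's fourteenth problem in dimension six}, Transform. Groups 5 (2000).

\bibitem{Fuj} T.~Fujita, \emph{Semipositive line bundles}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 30 (1983).

\bibitem{SGA2} A.~Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.

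\bibitem{Hab} W.~J.~Haboush, \emph{Reductive groups are geometrically reductive}, Ann. of Math. 102 (1975).

\bibitem{Hara} N.~Hara, \emph{Classification of two-dimensional $F$-regular and $F$-pure singularities}, Adv. Math. 133 (1998).

\bibitem{Kal} S.~Kaliman, \emph{Free $\mathbb C_+$-actions on $\mathbb C^3$ are translations}, Invent. Math. 156 (2004).

\bibitem{Kol} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem{Kur} K.~Kurano, \emph{Positive characteristic finite generation of symbolic Rees algebras and Roberts' counterexamples to the fourteenth problem of Hilbert}, Tokyo J. Math. 16 (1993).

\bibitem{Kuroda} S.~Kuroda, \emph{A counterexample to the fourteenth problem of Hilbert in dimension three}, Michigan Math. J. 53 (2005).

\bibitem{Lip} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES 36 (1969).

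\bibitem{Miy68} M.~Miyanishi, \emph{A remark on an iterative infinite higher derivation}, J. Math. Kyoto Univ. 8 (1968).

\bibitem{Miy85} M.~Miyanishi, \emph{Normal affine subalgebras of a polynomial ring}, in: Algebraic and topological theories, Kinokuniya, 1986.

\bibitem{Nag} M.~Nagata, \emph{Invariants of a group in an affine ring}, J. Math. Kyoto Univ. 3 (1964).

\bibitem{Rob} P.~Roberts, \emph{An infinitely generated symbolic blow-up in a power series ring and a new counterexample to Hilbert's fourteenth problem}, J. Algebra 132 (1990).

\bibitem{Wat} K.~Watanabe, \emph{Some remarks concerning Demazure's construction of normal graded rings}, Nagoya Math. J. 83 (1981).

\bibitem{Zar} O.~Zariski, \emph{Interpr\'etations alg\'ebrico-g\'eom\'etriques du quatorzi\`eme probl\`eme de Hilbert}, Bull. Sci. Math. 78 (1954).

\end{thebibliography}

\end{document}
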